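# Stability of planar rarefaction waves of arbitrary strength for the three-dimensional Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that planar rarefaction waves of arbitrary strength, and superpositions of two such waves, are asymptotically stable for the hard-sphere Boltzmann equation on $\mathbb R\times\mathbb T^2$. Earlier stability theorems restrict the strength and require the temperature to vary by a factor less than two. Our initial data may be discontinuous, decay only polynomially in velocity, and be far from the wave in $L^\infty$, provided their relative entropy is small. We also prove a Sobolev version that contains the theorem of T. Wang and Y. Wang, and deduce a hydrodynamic limit that is uniform in time.

## 1. Introduction and results

We study
$$\mathcal TF:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0)=F_0\ge0,\qquad x\in\mathbb D=\mathbb R\times\mathbb T^2,\ v\in\mathbb R^3. \tag{1.1}$$
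Here $Q(F,G)=Q^+(F,G)-\frac12(F\nu_G+G\nu_F)$, with
$$Q^+(F,G)=\frac14\iint_{\mathbb R^3\times\mathbb S^2}|v-v_*|F(v')G(v_*')\,d\sigma\,dv_*,\qquad \nu_F=\pi\int|v-v_*|F(v_*)\,dv_*,$$
and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. Both $Q$ and $Q^+$ are symmetric. For $U=(\rho,u,\theta)$ let $M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$.

### 1.1 Previous results

Liu, Yang, Yu and Zhao [1] proved the stability of rarefaction waves in one space dimension. T. Wang and Y. Wang [2] proved it for a single planar wave on $\mathbb D$, under perturbations that are small in a Gaussian-weighted $H^3_xL^2_v$ norm. Both proofs need
$$\sup\bar\theta<2\inf\bar\theta, \tag{1.2}$$
where $\bar\theta$ is the temperature of the wave. They also need the whole wave to lie near one global Maxwellian. In [2] this is the smallness of $\eta_0$, see Remark 2.1 there.

The later results known to us keep restrictions of this kind. The one-dimensional theorems on generic Riemann solutions by Wang and Yu [3] and by Choe, Kang and Kim [4] concern weak waves. The hydrodynamic limit to a planar rarefaction wave by Wang, Wang and Zhou [5] assumes (1.2), and holds up to time $\kappa^{-\eta}$, where $\kappa$ is the Knudsen number and $\eta$ is small.

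For the Navier–Stokes equations, strong rarefaction waves are known to be stable [6, 7], and weak planar waves were recently treated in $\mathbb R^3$ [8]. Boltzmann data of large amplitude and small entropy have been treated around a global Maxwellian [9, 10, 11].

### 1.2 The waves

Let $\alpha=u_1-\sqrt{15\theta}$ and $\beta=u_1+\sqrt{15\theta}$. Fix states $U_\pm$, with velocities parallel to $e_1$, such that
$$\rho_-\theta_-^{-3/2}=\rho_+\theta_+^{-3/2},\qquad \alpha_-\le\alpha_+<\beta_-\le\beta_+. \tag{1.3}$$
This says exactly that the Euler Riemann solution consists of a 1-rarefaction and a 3-rarefaction, either of which may be absent, without vacuum. **We assume nothing else about $U_\pm$.**

Put $w_1^\pm=(2\alpha_\pm+\beta_-)/3$ and $w_3^\pm=(2\beta_\pm+\alpha_+)/3$, so that $w_1^+<w_3^-$. For $w_i\in[w_i^-,w_i^+]$, let $\mathcal U(w_1,w_3)$ be the state with the value of $\rho\theta^{-3/2}$ in (1.3), with $u_2=u_3=0$, and with
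$$\alpha=(3w_1-\beta_-)/2,\qquad \beta=(3w_3-\alpha_+)/2.$$
The map $\mathcal U$ is smooth, and its range $\mathcal K$ is compact in $\{\rho,\theta>0\}$. The Riemann solution is $U^r(\xi)=\mathcal U(w_1^r(\xi),w_3^r(\xi))$, where $w_i^r(\xi)$ is the point of $[w_i^-,w_i^+]$ nearest to $\xi$. Write $M^r(t)=M_{U^r(x_1/t)}$.

Following [6], let $W_i$ solve $W_t+WW_x=0$ with $W_i(0,\pm\infty)=w_i^\pm$ and $\partial_xW_i(0,x)=c_i\langle x\rangle^{-2q}$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. For $0<\varepsilon\le1$, the smooth profile $\bar U=(\bar\rho,\bar ue_1,\bar\theta)=\mathcal U(w_1,w_3)$ is either of the following.

* **(I)** $q=1$ and $w_i=W_i(t+1/\varepsilon,x_1)$.
* **(II)** For a single wave, $q\ge1$ is fixed and $w_i=W_i(\varepsilon(1+t),\varepsilon x_1)$. This is the profile of [2].

Put $\bar M=M_{\bar U}$. As in [2], small $\varepsilon$ means that the initial transition layer is many mean free paths wide. It does not restrict the strength.

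### 1.3 Main results

Let $\|g\|_k=\sup\langle v\rangle^k|g|$, the supremum being over $x$ and $v$. Let
$$\phi(F|M)=F\log\frac FM-F+M,\qquad H(F|M)=\iint\phi(F|M)\,dv\,dx.$$

**Theorem A.** *Assume (1.3) and let $k>9$. There are $C_0,\gamma>0$ such that for every $A\ge1$ there are $\varepsilon_0,C_A>0$ with the following property. If*
$$0\le F_0\le A\langle v\rangle^{-k},\qquad H(F_0|\bar M(0))+\varepsilon\le\varepsilon_0,$$
*then (1.1) has a unique global nonnegative mild solution with $\|F(t)\|_k$ locally bounded. For all $t\ge0$,*
$$\|F(t)\|_k\le C_0A^3,\qquad H(F(t)|\bar M(t))\le C_0H(F_0|\bar M(0))+C_A\varepsilon^\gamma,$$
*and $\|F(t)-M^r(t)\|_k\to0$ as $t\to\infty$.*

For the Sobolev version, fix any global Maxwellian $M_\circ$ with temperature $\theta_\circ>\frac12\max\theta_\pm$. This condition only ensures that the wave belongs to the spaces $Y_j=L^2(\langle v\rangle^jM_\circ^{-1}dv)$. Write $H^sY_j=H^s(\mathbb D;Y_j)$.

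**Theorem B.** *Assume (1.3) and let $s\ge2$ be an integer. There are $\varepsilon_0,C>0$ with the following property. If $F_0\ge0$, $\varepsilon\le\varepsilon_0$ and*
$$\delta_0:=\|F_0-\bar M(0)\|^2_{H^sY_0}+H(F_0|\bar M(0))\le\varepsilon_0,$$
*then (1.1) has a unique global solution $F\ge0$ with $F-\bar M\in C_tH^sY_0\cap L^2_{t,\rm loc}H^sY_1$. It satisfies*
$$\sup_{t\ge0}\|F(t)-\bar M(t)\|^2_{H^sY_0}\le C(\delta_0+\varepsilon^{1/8}),\qquad \lim_{t\to\infty}\|F(t)-M^r(t)\|_{L^\infty_xY_0}=0.$$

Under (1.2) one may take $\theta_\circ<\inf\bar\theta$. Since $\phi(F|\bar M)\le(F-\bar M)^2/\bar M$, the entropy in $\delta_0$ is then bounded by a multiple of the first term. So Theorem B with $s=3$ and profile (II) contains Theorem 1.1 of [2].

**Corollary C.** *Assume (1.3) and let $k>9$.*

*(a) For each $A$ there is $\varepsilon_1>0$ such that the existence and convergence statements of Theorem A hold whenever $0\le F_0\le A\langle v\rangle^{-k}$ and $H(F_0|M^r(\tau))+1/\tau\le\varepsilon_1$ for some $\tau>0$.*

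*(b) Fix $\tau$ large. For every $\kappa>0$, the equation $\mathcal TF^\kappa=\kappa^{-1}Q(F^\kappa,F^\kappa)$ with $F^\kappa(0)=M^r(\kappa\tau)$ has a global planar solution. For every $t_0>0$,*
$$\sup_{t>0}\|F^\kappa(t)-M^r(t)\|_{L^2_{x_1}L^1_v}\le C\sqrt\kappa,\qquad \lim_{\kappa\to0}\sup_{t\ge t_0}\|F^\kappa(t)-M^r(t)\|_k=0.$$

We do not treat shocks, contact waves or the domain $\mathbb R^3$, and we claim no rate in $L^\infty$.

### 1.4 Method and classical tools

The restrictions in [1, 2] come from using coercivity of the linearized operator with respect to one global Maxwellian. We use the nonlinear H-theorem instead. The relative entropy is weighted by $\bar\theta$, as the fluid entropy is in [2], and is corrected by a Chapman–Enskog term of polynomial growth. The resulting estimate (Proposition 4.1) needs no Gaussian bound and no derivative of $F$.

Modulating the entropy dissipation and working with $\sqrt F$ are ideas from incompressible limits [12, 13]. Passing from small entropy to pointwise bounds goes back to [14, 9, 10]. The smallness of the gain term under polynomial weights is exploited in [15].

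Write $\Delta\varphi=\varphi'+\varphi'_*-\varphi-\varphi_*$, $\ d\mu=\frac1{16}|v-v_*|\,d\sigma\,dv_*dv$, and $\mathcal I=\operatorname{span}\{1,v,|v|^2\}$. Then
$$\int Q(g,G)\varphi\,dv=2\int gG_*\Delta\varphi\,d\mu,\qquad \int Q(F,F)\varphi\,dv=-\int(F'F_*'-FF_*)\Delta\varphi\,d\mu. \tag{1.4}$$
The entropy dissipation satisfies
$$D(F):=\int(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\mu\ge4\int\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2d\mu\ge2\int\frac{(F'F'_*-FF_*)^2}{F'F'_*+FF_*}\,d\mu. \tag{1.5}$$
We use four classical facts, in which $M=M_U$.

**(F1) Carleman's formula.** $Q^+(g,G)(v)=\int\frac{g(v')}{|v-v'|}\int_{P}G\,dS\,dv'$, where $P$ is the plane through $v$ orthogonal to $v-v'$.

**(F2) Grad [16].** The operator $\mathcal L_U\varphi=\frac14\iint|v-v_*|M_*\Delta\varphi\,d\sigma\,dv_*$ is self-adjoint and Fredholm in $L^2(M\,dv)$, with null space $\mathcal I$. The operators $g\mapsto M^{-1/2}Q^+(M,M^{1/2}g)$ and $g\mapsto M^{1/2}\nu_{M^{1/2}g}$ have kernels bounded by $C|v-w|^{-1}e^{-c|v-w|^2}$.

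**(F3) Spectral gap [17].** Let $d\mu_0=\frac1{16}\min(1,|v-v_*|)\,d\sigma\,dv_*dv$. If $\varphi\perp\mathcal I$ in $L^2(M\,dv)$, then $\int MM_*(\Delta\varphi)^2d\mu_0\ge c\int M\varphi^2dv$. By translation and scaling, $c$ is locally uniform in $U$.

**(F4) Velocity averaging [18].** If $J$ is a time interval of length one and $\varphi\in C_c^\infty(\{|v|<R\})$, then
$$\Big\|\int g\varphi\,dv\Big\|_{L^2(J;H^{1/2}(\mathbb D))}\le C_\varphi\big\||g|+|\mathcal Tg|\big\|_{L^2(J\times\mathbb D\times\{|v|<R\})}.$$
This form follows from the whole-space one by extending $g$ by free transport and cutting off in $t,x_2,x_3$.

Constants may depend on $U_\pm,q,k,s,M_\circ$, but never on $\varepsilon$ or on time. We write $f=F-\bar M$ and $|g|_j=\int\langle v\rangle^j|g|\,dv$. A subscript $x$ denotes $\partial_{x_1}$. Note that $\bar\nu:=\nu_{\bar M}\ge\nu_0\langle v\rangle$ for some $\nu_0>0$.

## 2. The profile

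With $D_t=\partial_t+\bar u\partial_{x_1}$, define the Euler residuals
$$\mathcal R_1=D_t\bar\rho+\bar\rho\bar u_x,\qquad \mathcal R_2=D_t\bar u+(\bar\rho\bar\theta)_x/\bar\rho,\qquad \mathcal R_3=D_t\bar\theta+\tfrac23\bar\theta\bar u_x.$$
Put $a=w_{1,x}+w_{3,x}\ge0$ and $b=|w_{1,xx}|+|w_{3,xx}|+|\mathcal R|$.

**Lemma 2.1.**

1. $|\bar\theta_x|/\sqrt{\bar\theta}\le2\bar u_x/\sqrt{15}$.
2. $\|a\|_{L^1}\le C$ and $\|a\|_{L^\infty}+\|a\|_{L^2}^2\le C/(t+1/\varepsilon)$. Derivatives of $\bar U$ of order $j\ge1$ are bounded by $C_ja$. Second derivatives are also bounded by $C(a^2+b)$.
3. $\int_0^\infty\|b\|_{L^2}\,dt\le C\varepsilon^{1/4}$.
4. $\bar U(t)-U^r(\cdot/t)\to0$ uniformly. For profile (I) and $t'=t+1/\varepsilon$,
$$\|\bar U(t)-U^r(\cdot/t')\|_{L^\infty}+\|\bar U(t)-U^r(\cdot/t')\|_{L^2}^2\le Ct'^{-1/2}.$$

*Proof.* Part 1 says that $\alpha$ and $\beta$ are nondecreasing along the profile.

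Let $W=W_i$, with datum $W^0$. Put $x=y+tW^0(y)$ and $J=1+tW^0_y$. Then $W_x=W^0_y/J\le C/(1+t)$ and $W_{xx}=W^0_{yy}/J^3$. Since $\partial_x=J^{-1}\partial_y$ and $|\partial_y^jW^0_y|\le C_jW^0_y$, we have $|\partial_x^jW_x|\le C_jW_x$. Together with the Burgers equation, this gives part 2.

Splitting the following integral at $\langle y\rangle^{2q}=1+t$, we find
$$\|W_{xx}\|_{L^2}^2\le C\int\langle y\rangle^{-4q-2}(1+t\langle y\rangle^{-2q})^{-5}dy\le C(1+t)^{-2-1/(2q)}.$$
So $\int_0^\infty\|w_{i,xx}\|_{L^2}dt$ is $O(\varepsilon^{1/4})$ in case (I) and $O(\varepsilon^{1/2})$ in case (II).

At constant entropy, the Euler equations read $\alpha_t+\frac{2\alpha+\beta}3\alpha_x=0$ and $\beta_t+\frac{2\beta+\alpha}3\beta_x=0$. Hence
$$|\mathcal R|\le C\big[(w_3-w_3^-)w_{1,x}+(w_1^+-w_1)w_{3,x}\big].$$
This vanishes for a single wave. In case (I), the feet $y_i=x_1-t'w_i$ of the characteristics satisfy $y_1-y_3\ge2ct'$ for some $c>0$. So one of two cases occurs.

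* On $\{y_1\ge ct'\}$ we have $w_{1,x}\le Ct'^{-2}$, and the integral of $w_{1,x}$ over this set is at most $C/t'$.
* On $\{y_3\le-ct'\}$ we have $w_3-w_3^-\le C/t'$.

In both cases the first product has $L^2$ norm $O(t'^{-3/2})$. The second product is symmetric. This proves part 3.

Finally, $x/t=W+y/t$ gives $|W-w^r(x/t)|\le\min(|y|/t,C\langle y\rangle^{-1})\le Ct^{-1/2}$. For $q=1$ and $t\ge1$, the square of this minimum has integral $O(t^{-1/2})$ against $dx=J\,dy$. Since $U^r$ is Lipschitz and locally constant outside a bounded interval, we also have
$$\Big\|U^r\big(\tfrac{\cdot}{t+\tau}\big)-U^r\big(\tfrac\cdot t\big)\Big\|_{L^\infty}\le\frac{C\tau}{t+\tau},\qquad \Big\|U^r\big(\tfrac{\cdot}{t+\tau}\big)-U^r\big(\tfrac\cdot t\big)\Big\|_{L^2}^2\le C\tau. \tag{2.1}$$
Part 4 follows. ∎

Let $V=(v-\bar ue_1)/\sqrt{\bar\theta}$. Direct differentiation gives
$$\mathcal T\log\bar M=p+r,\qquad \mathcal T\bar\theta=\ell+\mathcal R_3, \tag{2.2}$$
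where
$$p=\bar u_x\Big(V_1^2-\frac{|V|^2}3\Big)+\frac{\bar\theta_x}{2\sqrt{\bar\theta}}V_1(|V|^2-5),\qquad \ell=-\frac23\bar\theta\bar u_x+\sqrt{\bar\theta}\,\bar\theta_xV_1,$$
$$r=\frac{\mathcal R_1}{\bar\rho}+\frac{V_1\mathcal R_2}{\sqrt{\bar\theta}}+\frac{|V|^2-3}{2\bar\theta}\mathcal R_3.$$
Here $r\in\mathcal I$, and $p\perp\mathcal I$ in $L^2(\bar M\,dv)$.

## 3. Estimates in the velocity variable

Fix $n\in(6,8]$. Put $m=n/2-1\in(2,3]$ and $\gamma=\min(1-6/n,\,1/8)$.

**Lemma 3.1 (corrector).** *There is $\psi(t,x_1,v)$ with $\mathcal L_{\bar U}\psi=p$, with $\psi\perp\mathcal I$ in $L^2(\bar M\,dv)$, and with*
$$|\psi|\le Ca\langle v\rangle^m,\qquad |\mathcal T(\bar\theta\psi)|\le C(a^2+b)\langle v\rangle^{m+1}.$$

*Proof.* Let $B_j=\langle v\rangle^jL^\infty$ and $M=M_U$. Let $\Pi_U$ be the orthogonal projection onto $\mathcal I$ in $L^2(M\,dv)$. The operator $\mathcal L_U-\Pi_U:B_m\to B_{m+1}$ is bounded and depends smoothly on $U$. It is injective by (F2). We show that it is onto.

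Given $g\in B_{m+1}$, (F2) provides $\varphi\in L^2(M\,dv)$ with $(\mathcal L_U-\Pi_U)\varphi=g$. Then
$$\nu_M|\varphi|\le\mathcal G|\varphi|+C\langle v\rangle^{m+1},\qquad \mathcal G\varphi:=\frac12\iint|v-v_*|M_*\varphi'\,d\sigma\,dv_*=\frac{2Q^+(M,M\varphi)}M.$$
By the kernel bound in (F2), $\mathcal G$ is bounded on $L^2(M\,dv)$ and $\mathcal G|\varphi|$ is locally bounded. So $\varphi$ is locally bounded. Hence $\varphi_R=|\varphi|1_{|v|>R}$ satisfies
$$\varphi_R\le\mathcal G_R\varphi_R+C_R\langle v\rangle^m,\qquad \mathcal G_R:=1_{|v|>R}\,\nu_M^{-1}\mathcal G.$$

For fixed $v_*$ and $|v|\to\infty$, we have $|v'|^2/|v|^2=\frac12(1+\sigma\cdot v/|v|)+o(1)$. The main term is uniformly distributed on $[0,1]$. By dominated convergence,
$$\frac{\mathcal G\langle\cdot\rangle^m}{\nu_M\langle v\rangle^m}\longrightarrow\frac4{m+2}<1.$$
For large $R$, the positive operator $\mathcal G_R$ therefore satisfies $\mathcal G_R\langle v\rangle^m\le(1-c)\langle v\rangle^m$. It also has norm less than one on $L^2(M\,dv)$, because $\nu_M\to\infty$. Iterating the inequality for $\varphi_R$ gives $\varphi\in B_m$.

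Thus $(\mathcal L_U-\Pi_U)^{-1}:B_{m+1}\to B_m$ exists and is smooth in $U$. Put $\psi=(\mathcal L_{\bar U}-\Pi_{\bar U})^{-1}p$. Applying $\Pi_{\bar U}$ to the equation shows that $\Pi_{\bar U}\psi=0$. Moreover $\psi=\bar u_x\psi_1(\bar U)+\bar\theta_x\psi_2(\bar U)$, with smooth $B_m$-valued maps $\psi_1,\psi_2$. The bounds follow from Lemma 2.1. ∎

Let $d(F,G)=\|\sqrt F-\sqrt G\|_{L^2_v}$. We will use the elementary inequalities $d(F,G)^2\le|F-G|_0$ and
$$(\sqrt F-\sqrt M)^2\le\phi(F|M)\le C(\sqrt F-\sqrt M)^2\big(1+\log_+(F/M)\big). \tag{3.1}$$

**Lemma 3.2.** *There is $\delta>0$, depending only on $\mathcal K$, with the following property. If $F\ge0$ and $|F-\bar M|_0\le\delta$, then there is a Maxwellian $M=M_U$ such that*
$$d(F,M)+|U-\bar U|\le C\,d(F,\bar M),\qquad d(F,M)\le C\sqrt{D(F)}.$$

*Proof.* The map $U\mapsto\sqrt{M_U}\in L^2$ is a smooth injective immersion. It is therefore bi-Lipschitz on a compact neighbourhood $\mathcal K'$ of $\mathcal K$ in the five-dimensional state space. Let $U$ minimize $d(F,M_U)$ over $\mathcal K'$. Then $d(F,M)\le d(F,\bar M)$ and $d(M,\bar M)\le2d(F,\bar M)$. This gives the first inequality.

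For small $\delta$ the minimizer is interior, so $g=\sqrt F-\sqrt M$ is orthogonal to $\sqrt M\,\mathcal I$. We have
$$\sqrt{F'F_*'}-\sqrt{FF_*}=\sqrt{MM_*}\,\Delta(g/\sqrt M)+g'g_*'-gg_*.$$
Take norms in $L^2(\mu_0)$. The measure $\mu_0\le\mu$ has bounded density and is invariant under collisions. So (F3) and (1.5) give $c\|g\|_{L^2}\le\sqrt{D(F)}+C\|g\|_{L^2}^2$. The last term is absorbed because $\|g\|_{L^2}\le\sqrt\delta$. ∎

We decrease $\delta$ so that, in this lemma, $|\log(\rho/\bar\rho)|\le1$ and $|\log(\theta/\bar\theta)|\le1$. Since $\nu_F\ge\int\min(1,|v-v_*|)F_*\,dv_*$, we may also assume that
$$F\ge0,\quad |F-\bar M|_0\le\delta\quad\Longrightarrow\quad\nu_F\ge\nu_1>0. \tag{3.2}$$

**Lemma 3.3.** *If $F\ge0$, $\int(\langle v\rangle^nF+F^2)\,dv\le K$, and $M=M_U$ with $U\in\mathcal K'$, then*
$$|F-M|_{m+1}\le C_K\,d(F,M),\qquad \int\langle v\rangle\phi(F|M)\,dv\le C_K\,d(F,M)^{1+\gamma}.$$

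*Proof.* The first bound is the Cauchy–Schwarz inequality, since $2(m+1)=n$.

For the second, let $g=\sqrt F-\sqrt M$ and $\omega=\langle v\rangle^3+(\log_+F)^{3/2}$. By (3.1), $\langle v\rangle\phi\le Cg^2\omega$. Since $g^2\le F+M$, we have $\int g^2\omega^{n/3}\le C_K$. Hölder's inequality gives $\int g^2\omega\le C_K\,d(F,M)^{2-6/n}$. This suffices because $d(F,M)\le C_K$. ∎

By (1.4) and $Q(\bar M,\bar M)=0$,
$$\int Q(F,F)\psi\,dv=\int fp\,dv+\int Q(f,f)\psi\,dv. \tag{3.3}$$
The main term in the entropy identity will be
$$\mathcal B(F)=\int\big[\bar\theta\,Q(F-\bar M,F-\bar M)\psi+\ell\,\phi(F|\bar M)\big]dv.$$
On Maxwellians it reduces to the fluid expression found in [2].

**Lemma 3.4.** *Let $M=M_{(\rho,u,\theta)}$, $s_1=\log(\bar\rho/\rho)$ and $s_2=\log(\theta/\bar\theta)$. If $|s_1|,|s_2|\le1$, then $\mathcal B(M)\le0$.*

*Proof.* By (3.3), the first term of $\mathcal B(M)$ equals $-\bar\theta\int Mp\,dv$. Put $z=(u-\bar ue_1)/\sqrt{\bar\theta}$, $\ \Psi(s)=e^s-1-s$, and $Z=\frac12(|z|^2+5e^{s_2}-5)$. Gaussian integration gives
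$$\int Mp\,dv=\rho\Big[\bar u_x\Big(z_1^2-\frac{|z|^2}3\Big)+\frac{\bar\theta_x}{\sqrt{\bar\theta}}z_1Z\Big],$$
$$\int\phi(M|\bar M)\,dv=\rho\Big[\Psi(s_1)+\frac32\Psi(s_2)+\frac{|z|^2}2\Big],\qquad \int V_1\phi(M|\bar M)\,dv=\rho z_1\Big[Z-s_1-\frac32s_2\Big].$$
Therefore
$$-\frac{\mathcal B(M)}{\rho\bar\theta}=\bar u_x\Big[z_1^2+\frac23\Psi(s_1)+\Psi(s_2)\Big]+\frac{\bar\theta_x}{\sqrt{\bar\theta}}z_1\Big(s_1+\frac32s_2\Big).$$
Let $S=s_1^2/6+s_2^2/4$. Since $\Psi(s)\ge s^2/4$ on $[-1,1]$, the first term is at least $\bar u_x(z_1^2+S)$. Also $(s_1+\frac32s_2)^2\le15S$. By Lemma 2.1(1), the second term is at most $2\bar u_x|z_1|\sqrt S$ in absolute value. The sum is nonnegative. ∎

## 4. The entropy estimate

Write $h(t,x)=\int\phi(F|\bar M)\,dv$, and
$$H(t)=\int h\,dx,\qquad E(t)=\int\bar\theta h\,dx,\qquad \Lambda(t)=\sup_{y\in\mathbb R}\int_{[y,y+1]\times\mathbb T^2}|f(t,x)|_0\,dx.$$
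The quantities $E$ and $H$ are comparable.

**Proposition 4.1.** *Let $F\ge0$ be a mild solution on $[0,T]$ with $H(0)<\infty$ and*
$$\int\big(\langle v\rangle^nF+F^2+Q^+(F,F)^2\big)dv\le K\quad\text{for all }t,x. \tag{4.1}$$
*Then $E$ is finite and continuous. Suppose also that*
$$|f(t,x)|_0\le\delta\quad\text{for all }x\text{ and }T_1\le t\le T, \tag{4.2}$$
*and that $\varepsilon$ is small in terms of $K$ and $T_1$. Then:*

*(a) $\sup_{[0,T]}H\le C_0H(0)+C_{K,T_1}\varepsilon^\gamma$, where $C_0$ depends only on $U_\pm$.*

*(b) If the hypotheses hold on $[0,\infty)$, then $\Lambda(t)\to0$.*

*Proof.* In this proof $C$ may depend on $K$ and $T_1$. By Lemma 3.3 and (3.1),
$$h\le C,\qquad |f|_{m+1}+\int\langle v\rangle\phi(F|\bar M)\,dv\le C\sqrt h. \tag{4.3}$$

**Step 1: the weighted H-theorem.** The local H-theorem holds under (4.1). To see this, apply the chain rule to $F_\eta\log F_\eta$, where $F_\eta=F+\eta e^{-|v|^2}$, and let $\eta\downarrow0$. The gain term converges by monotone convergence, and the other terms by dominated convergence.

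With $\phi=\phi(F|\bar M)$ and $D=D(F)$, (2.2) then gives
$$\partial_t(\bar\theta h)+\operatorname{div}_x\int v\bar\theta\phi\,dv+\bar\theta D=\int\big[\ell\phi-\bar\theta f(p+r)\big]dv+\mathcal R_3h. \tag{4.4}$$
By (4.3), the flux is $O(\sqrt h)$ and the right side is $O(a\sqrt h)$. Test against $\chi_L=e^{-\langle x_1\rangle/L}$. These two terms contribute at most $CL^{-1/2}(\int\chi_Lh)^{1/2}$ and $C\|a\|_{L^2}(\int\chi_Lh)^{1/2}$ respectively.

Gronwall's inequality bounds $\int\chi_Lh$ uniformly in $L$. Letting $L\to\infty$, we may integrate (4.4) over $\mathbb D$ with no flux term. In particular, $E$ is finite and absolutely continuous.

**Step 2: the corrected identity.** Define
$$I(t)=\iint\bar\theta f\psi\,dv\,dx,\qquad N(F)=\int FF_*(\Delta\psi)^2d\mu,\qquad \widetilde D=D+2\int Q(F,F)\psi\,dv+N(F).$$
By (1.4), (1.5) and the Cauchy–Schwarz inequality, $|\int Q(F,F)\psi\,dv|\le\sqrt{D\,N(F)}$. Also $N(F)\le Ca^2$, since $2m+1=n-1$. Hence
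$$\widetilde D\ge\big(\sqrt D-\sqrt{N(F)}\big)^2\ge0,\qquad \sqrt D\le\widetilde D^{1/2}+Ca. \tag{4.5}$$

By Lemma 3.1, $\int\psi\,\mathcal T\bar M\,dv=\int\bar M\psi\,\mathcal L_{\bar U}\psi\,dv=-N(\bar M)$. Therefore
$$I'=\int\Big[\bar\theta\int Q(F,F)\psi\,dv+\bar\theta N(\bar M)+\int f\,\mathcal T(\bar\theta\psi)\,dv\Big]dx.$$
Subtract this from the integral of (4.4). By (3.3), the linear term $\int fp\,dv$ cancels, and we obtain the exact identity
$$(E-I)'+\int\bar\theta\widetilde D\,dx=\int\big[\mathcal B(F)+\mathrm{Err}\big]dx, \tag{4.6}$$
where
$$\mathrm{Err}=\bar\theta\big(N(F)-N(\bar M)\big)+\mathcal R_3h-\int f\big(\bar\theta r+\mathcal T(\bar\theta\psi)\big)dv.$$

**Step 3: pointwise bounds.** We have $|N(F)-N(\bar M)|\le Ca^2|f|_{n-1}$ and
$$|f|_{n-1}\le|f|_{n/2}^{2/n}\,|f|_n^{1-2/n}\le Ch^{1/8}.$$
With (4.3) and Lemma 3.1, this gives
$$|\mathrm{Err}|\le C(a^2h^{1/8}+b\sqrt h). \tag{4.7}$$

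By (1.4), $|\int Q(g,G)\psi\,dv|\le Ca|g|_{m+1}|G|_{m+1}$. In particular $|\mathcal B(F)|\le Ca\sqrt h$. We use this bound for $t\le T_1$.

For $t\ge T_1$, take $M$ from Lemma 3.2 and put $d=d(F,M)$. We have
$$Q(f,f)-Q(M-\bar M,M-\bar M)=Q(F-M,\,F+M-2\bar M),$$
$$\phi(F|\bar M)-\phi(M|\bar M)=\phi(F|M)+(F-M)\log(M/\bar M), \tag{4.8}$$
and $|\log(M/\bar M)|\le C\sqrt h\,\langle v\rangle^2$. Lemmas 3.3 and 3.4 give
$$\mathcal B(F)\le\mathcal B(F)-\mathcal B(M)\le Ca\big(d\sqrt h+d^{1+\gamma}\big).$$
By Lemma 3.2 and (4.5), $d\le C(\widetilde D^{1/2}+a)$. Young's inequality and $2/(1-\gamma)\ge2+\gamma$ now yield
$$\mathcal B(F)\le\tfrac12\bar\theta\widetilde D+C\big(a^2\sqrt h+a^{2+\gamma}\big). \tag{4.9}$$

**Step 4: integration.** Since $\|a\|_{L^1}\le C$, Hölder's inequality gives
$$\int a^2h^{1/8}dx\le C\|a\|_{L^\infty}^{9/8}H^{1/8},\qquad \int a^{2+\gamma}dx\le C\|a\|_{L^\infty}^{1+\gamma},\qquad \int b\sqrt h\,dx\le\|b\|_{L^2}H^{1/2}.$$
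Also $|I|+\int a\sqrt h\,dx\le C\varepsilon^{1/2}H^{1/2}$. Integrating (4.6) and using (4.7), (4.9) and Lemma 2.1, we get
$$E(t)+\frac12\int_0^t\!\!\int\bar\theta\widetilde D\,dx\,dt'\le E(0)+C\varepsilon^\gamma\Big(1+\sup_{[0,t]}H\Big).$$
For small $\varepsilon$ the supremum is absorbed. This proves (a), and shows that $\widetilde D\in L^1_{t,x}$.

**Step 5: local decay.** Put $\omega=\sqrt D+a$. By (4.5) and Step 4, $\int_{t-2L}^t\|\omega\|_{L^2}^2\,dt'\to0$ for each fixed $L$. By (1.5), $|\mathcal Tf|_0\le C\omega$. For $t\ge T_1$, Lemmas 3.2 and 3.3 show that, for suitable $C$ and $c$,
$$g:=\big(|f|-C\sqrt h\,e^{-c|v|^2}\big)_+\quad\text{satisfies}\quad|g|_0\le C\omega.$$
For $\tau\in[L,2L]$ and large $t$, integration along characteristics gives
$$|f(t,x,v)|\le\big(C\sqrt h\,e^{-c|v|^2}+g\big)(t-\tau,x-\tau v,v)+\int_0^{2L}|\mathcal Tf|(t-\tau',x-\tau'v,v)\,d\tau'.$$
Integrate over $x$ in a unit slab and over $|v|\le R$, and average in $\tau$.

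The terms with $g$ and $\mathcal Tf$ involve only a slab of length $1+4RL$. They contribute at most $C_{R,L}(\int_{t-2L}^t\|\omega\|_{L^2}^2)^{1/2}$, which tends to zero.

For the first term, put $\hat h=\int_{\mathbb T^2}h\,dx_2dx_3$. By the Cauchy–Schwarz inequality, it contributes at most
$$C\sup_{x_1}\int\hat h(t-\tau,x_1-\tau v_1)^{1/2}e^{-cv_1^2}dv_1\le CL^{-1/2}\sup H^{1/2}.$$
Velocities $|v|>R$ contribute at most $CR^{-n}$. All bounds are uniform in the position of the slab. Letting $t\to\infty$ and then $R,L\to\infty$ proves (b). ∎

## 5. Proof of Theorem A

### 5.1 The gain term

**Lemma 5.1.** *Let $k>9$ and $F\ge0$. Then*
$$|Q^+(g,G)|+|G\nu_g|\le C\|G\|_k\min\big\{\|g\|_k\langle v\rangle^{1-k},\ \|g\|_k^{1/2}|g|_0^{1/2}\big\}, \tag{5.1}$$
$$\langle v\rangle^kQ^+(F,F)\le\tfrac34\nu_F\sup_{|w|\ge|v|/2}\langle w\rangle^kF(w)+C\|F\|_k^2\langle v\rangle^{4-k}, \tag{5.2}$$
$$2\langle v\rangle^{k-1}|Q^+(F,g)|\le\big(\tfrac34\nu_F+C\|F\|_k\big)\|g\|_{k-1}. \tag{5.3}$$

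*Proof.* Let $l\in\{k-1,k\}$. By (F1), $|Q^+(g,G)|\le C\|G\|_l\int|g(v')||v-v'|^{-1}dv'$. Also $|\nu_g|\le C\langle v\rangle|g|_1$. The Cauchy–Schwarz inequality gives the second bound in (5.1). All the other claims follow for bounded $v$.

For large $|v|$, fix a small $\eta>0$ and split each function as $g=g^\flat+g^\sharp$, where $g^\flat=g\,1_{|\cdot|\le\eta|v|}$. By conservation of energy, $Q^+(g^\flat,G^\flat)(v)=0$. So at $v$,
$$Q^+(g,G)=Q^+(g^\flat,G)+Q^+(G^\flat,g)+Q^+(g^\sharp,G^\sharp).$$
By (F1), the last term is at most $C\|g\|_l\|G\|_l\langle v\rangle^{4-2l}$ in absolute value.

If $|v'|\le\eta|v|$, the plane $P$ in (F1) has distance at least $\sqrt{1-\eta^2}\,|v|$ from the origin. Hence
$$\int_P|w|^{-l}dS\le\frac{2\pi}{l-2}(1-\eta^2)^{1-l/2}|v|^{2-l}.$$
Also $|v-v'|^{-1}\le(1-\eta)^{-2}|v|^{-2}|v-v'|$. Since $4/(l-2)<2/3$, for small $\eta$ and large $|v|$ we obtain
$$2\langle v\rangle^l|Q^+(g^\flat,G)(v)|\le\tfrac34\,\nu_{|g|}(v)\sup_{|w|\ge|v|/2}\langle w\rangle^l|G(w)|.$$
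With $l=k$ this gives (5.1) and (5.2). For (5.3), use $l=k-1$ on $Q^+(F^\flat,g)$ and $Q^+(F^\sharp,g^\sharp)$, and use $l=k$ on $Q^+(g^\flat,F)$. ∎

We also use the following comparison principle. Suppose $\mathcal Tg+\nu g=S$, where $\nu\ge0$ and $|S|\le\nu X+Z$ for constants $X,Z$. Then, along characteristics,
$$|g(t)|\le e^{-\int_0^t\nu}|g(0)|+\big(1-e^{-\int_0^t\nu}\big)X+Z\int_0^te^{-\int_\tau^t\nu}d\tau. \tag{5.4}$$

### 5.2 Local existence and uniqueness

Suppose $F_0\ge0$ is Borel and $\|F_0\|_k\le B$. Starting from $F^0=0$, solve
$$\mathcal TF^{j+1}+\nu_{F^j}F^{j+1}=Q^+(F^j,F^j),\qquad F^{j+1}(0)=F_0. \tag{5.5}$$
The iterates are nonnegative. By (5.2) and (5.4), they satisfy $\|F^j\|_k\le2B$ on $[0,c/B]$ for a small constant $c$.

With $G=\frac12(F^j+F^{j-1})$, the differences $g^j=F^{j+1}-F^j$ solve
$$\mathcal Tg^j+\nu_Gg^j=2Q^+(G,g^{j-1})-\tfrac12(F^{j+1}+F^j)\nu_{g^{j-1}}.$$
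By (5.3) and (5.4), $\sup_t\|g^j\|_{k-1}\le(\frac34+Cc)\sup_t\|g^{j-1}\|_{k-1}$. For small $c$ the iterates converge to a mild solution with $\|F\|_k\le2B$ on $[0,c/B]$. The same estimate gives uniqueness.

### 5.3 The global bound

Let $A_1=C_*A^3$, where $C_*\ge2$ will be fixed independently of $A$. We claim that, for small $\varepsilon_0$ and any $T$,
$$X:=\sup_{[0,T]}\|F\|_k\le2A_1\quad\Longrightarrow\quad X\le A_1. \tag{5.6}$$
Repeated use of §5.2 then gives a global solution with $\|F\|_k\le A_1$.

Assume $X\le2A_1$. Below, $C_A$ may depend on $A_1$, while $C$ depends on neither $A$ nor $C_*$. Condition (4.1) holds with $n=\min\{8,(k+3)/2\}$ and $K=C_A$.

**Step 1: smallness of the collisional part in $L^\infty_xL^1_v$.** We have
$$\mathcal Tf+\bar\nu f=S:=Q^+(f,F+\bar M)-F\nu_f-\mathcal T\bar M.$$
Write $f=f^{\rm in}+f^{\rm col}$, where $f^{\rm in}$ solves the homogeneous equation with datum $f(0)$. Then $\|f^{\rm in}(t)\|_k\le CAe^{-\nu_0t}$. Choose $T_1\le CA$ such that $|f^{\rm in}|_0\le\delta/2$ for $t\ge T_1$.

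The geometric mean of the two bounds in (5.1) gives
$$|S|\le C_A\big(|f|_0^{1/4}+a\big)\langle v\rangle^{-4}. \tag{5.7}$$
For $\Theta\ge0$ on $\mathbb D$, substitute $y=\tau v$ and sum over unit cubes to get
$$\int\Theta(x-\tau v)\langle v\rangle^{-4}dv\le C(1+\tau^{-3})\sup_{y_1}\int_{[y_1,y_1+1]\times\mathbb T^2}\Theta.$$
Apply this to $\Theta=|f|_0^{1/4}\le C_A$. Duhamel's formula and Jensen's inequality give
$$\sup_x|f^{\rm col}(t,x)|_0\le C_A\int_0^te^{-\nu_0\tau}\Big[\min\big\{1,(1+\tau^{-3})\Lambda(t-\tau)^{1/4}\big\}+\|a(t-\tau)\|_{L^\infty}\Big]d\tau. \tag{5.8}$$

By (4.3), $\Lambda\le C_A\sqrt E$. So for any $\zeta\in(0,\delta/2]$ there is $E_*>0$ with the following property. If $\varepsilon$ is small and $E\le E_*$ on $[0,T']\subset[0,T]$, then
$$|f^{\rm col}(t,x)|_0\le\zeta\quad\text{on }[0,T']\times\mathbb D. \tag{5.9}$$
In that case (4.2) holds up to time $T'$. If $\varepsilon_0$ is small in terms of $A_1$ and $\zeta$, Proposition 4.1(a) gives $E\le E_*/2$ on $[0,T']$. Since $E$ is continuous, (4.2) and (5.9) hold up to time $T$.

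**Step 2: the pointwise bound.** By (5.2), there is $R=R(A_1)$ such that
$$\langle v\rangle^kQ^+(F,F)\le\tfrac34X\nu_F+1\qquad\text{for }|v|\ge R.$$

For $|v|\le R$, put $G=|\bar M+f^{\rm in}|$. Then $\|G\|_k\le CA$ and $|F-G|\le|f^{\rm col}|$. By (5.1), (5.9) and the Cauchy–Schwarz inequality,
$$|Q^+(F,F)-Q^+(G,G)|+|\nu_F-\nu_G|\le C_A\langle R\rangle\zeta^{1/2}.$$
Apply (5.2) to $G$, and choose $\zeta$ small in terms of $A_1$. Combining the two velocity ranges, we get for all $v$
$$\langle v\rangle^kQ^+(F,F)\le\nu_F\max\{\tfrac34X,CA\}+CA^2.$$

By (3.2), $\nu_F\ge\nu_1$ for $t\ge T_1$. Hence (5.4), applied to $\langle v\rangle^kF$, gives
$$X\le\max\{\tfrac34X,CA\}+CA^2(T_1+1/\nu_1).$$
Thus $X\le C'A^3$, with $C'$ independent of $C_*$. Taking $C_*\ge C'$ proves (5.6). The entropy bound in Theorem A is Proposition 4.1(a).

### 5.4 Convergence

By Proposition 4.1(b), $\Lambda(t)\to0$. Dominated convergence in (5.8) gives $\sup_x|f(t,x)|_0\to0$. Then (5.7) and Duhamel's formula give $\sup_{x,v}|f(t)|\to0$.

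It remains to control large velocities. Put
$$\Omega(R)=\limsup_{t\to\infty}\ \sup_{x,\ |v|\ge R}\langle v\rangle^kF.$$
Apply (5.2) and (5.4) from a late initial time, using $\nu_F\ge\nu_1$. This gives $\Omega(R)\le\frac34\Omega(R/2)+C_AR^{4-k}$. Since $\Omega$ is bounded and nonincreasing, $\Omega(R)\to0$ as $R\to\infty$. Hence $\|f(t)\|_k\to0$, and Lemma 2.1(4) completes the proof. ∎

### 5.5 Proof of Corollary C

Use profile (I) with $\varepsilon=1/\tau$. By (4.8) with $M=M^r(\tau)$, Lemma 3.3 and Lemma 2.1(4),
$$H(F_0|\bar M(0))\le2H(F_0|M^r(\tau))+C_A\tau^{-1/2}.$$
So (a) follows from Theorem A.

For (b), let $F$ be the solution with datum $M^r(\tau)$. It is planar by uniqueness. By the entropy bound, (4.3), Lemma 2.1(4) and (2.1),
$$\sup_{t>0}\|F(t)-M^r(t)\|_{L^2_{x_1}L^1_v}<\infty.$$
Now put $F^\kappa(t,x_1,v)=F(t/\kappa,x_1/\kappa,v)$. Since $M^r$ is invariant under this scaling, both claims follow. ∎

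## 6. Proof of Theorem B

For small $\varepsilon$, the profile stays in a fixed compact set $\mathcal K_\circ\subset\mathcal K$ on which $\theta<2\theta_\circ$. This follows from Lemma 2.1(4) in case (I), and from monotonicity in case (II). Near $\mathcal K_\circ$, the map $U\mapsto M_U\in Y_j$ is smooth for every $j$.

**Step 1: collision estimates.** By the Cauchy–Schwarz inequality,
$$|Q^+(g,G)|^2\le\frac{\nu_{M_\circ}}4\iint|v-v_*|\frac{g'^2G_*'^2}{M_\circ(v_*)}\,d\sigma\,dv_*.$$
Divide by $\nu_{M_\circ}M_\circ$, integrate, and exchange pre- and post-collisional variables. This gives the first of the standard bounds
$$\|Q^+(g,G)\|_{Y_{-1}}\le C\big(\|g\|_{Y_1}\|G\|_{Y_0}+\|g\|_{Y_0}\|G\|_{Y_1}\big),\qquad \|G\nu_g\|_{Y_{-1}}\le C\|G\|_{Y_1}\|g\|_{Y_0}. \tag{6.1}$$
The second follows from $|\nu_g|\le C\langle v\rangle\|g\|_{Y_0}$.

Let $\mathcal A_Ug=2Q^+(M_U,g)-M_U\nu_g$. By (6.1), $\mathcal A_U:Y_1\to Y_{-1}$ depends smoothly on $U$. We claim that it is compact.

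By (6.1), we may replace $M_U$ by $M_U1_{|v|\le R}\le C_RM_\circ$, with an error that is small in operator norm. After conjugation by $\sqrt{M_\circ}$, the new kernel obeys the bound in (F2). Its restriction to $|v|\le R'$ is Hilbert–Schmidt, and the remainder has norm $O(R'^{-1/2})$ into $Y_{-1}$. This proves the claim.

Now approximate $\mathcal A_U$ by finite-rank operators at finitely many $U$. For every $\eta>0$ we obtain finitely many $\varphi_i\in C_c^\infty$ such that
$$\|\mathcal A_Ug\|_{Y_{-1}}^2\le\eta\|g\|_{Y_1}^2+\sum_i\Big|\int g\varphi_i\,dv\Big|^2\qquad\text{for all }U\in\mathcal K_\circ. \tag{6.2}$$

**Step 2: local existence.** For $T\le1$ let
$$[g]^2=\sup_{t\le T}\|g\|^2_{H^sY_0}+\int_0^T\|g\|_{H^sY_1}^2dt.$$
Derivatives of $\bar\nu$ are $O(\varepsilon\langle v\rangle)$. So for small $\varepsilon$ the energy estimate for $\mathcal Tg+\bar\nu g=S$ reads
$$[g]\le C\|g(0)\|_{H^sY_0}+C\|S\|_{L^2_tH^sY_{-1}}.$$
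Use the positive iteration (5.5), starting from $F^0=\bar M$. In terms of $f^j=F^j-\bar M$ it reads
$$\mathcal Tf^{j+1}+\bar\nu f^{j+1}=\mathcal A_{\bar U}f^j+Q^+(f^j,f^j)-f^{j+1}\nu_{f^j}-\mathcal T\bar M.$$
The velocity is only a parameter in this linear equation for $f^{j+1}$, so the estimate can be justified first on bounded velocity sets. By (6.1), (6.2) and the product rule in $H^s$, $s\ge2$,
$$[f^{j+1}]\le C\big(\|f(0)\|_{H^sY_0}+\sqrt\varepsilon\big)+C\big(\sqrt\eta+C_\eta\sqrt T+\varepsilon+[f^j]+[f^{j+1}]\big)[f^j].$$
Choose $\eta$ small and then $T$ small. For small data and small $\varepsilon$, the iterates stay in a small ball, and the same bounds show that their differences contract. This gives a unique nonnegative solution on a time interval of fixed length.

**Step 3: a localized energy estimate.** Let $\chi=1$, or $\chi=e^{-\lambda\langle x_1-y\rangle}$ with $y\in\mathbb R$ and $\lambda>0$ small and fixed. Put
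$$g=\chi f,\qquad \mathcal E_\chi=\|g\|^2_{H^sY_0},\qquad \mathcal D_\chi=\|g\|^2_{H^sY_1},\qquad g_i=\int g\varphi_i\,dv.$$
Then
$$\mathcal Tg+\bar\nu g=\mathcal A_{\bar U}g+\chi Q(f,f)+v_1(\log\chi)_x\,g-\chi\mathcal T\bar M.$$
In $H^sY_{-1}$, the last three terms have norms at most $C\sqrt{\mathcal E_1\mathcal D_\chi}$, $\ C\lambda\sqrt{\mathcal D_\chi}$ and $C\|a\|_{L^2}$ respectively. For the first of these, apply (6.1) pointwise in $x$ and put $\chi$ on the factor measured in $Y_1$. Commutators of derivatives with $\bar\nu$ and $\mathcal A_{\bar U}$ have norm $O(\varepsilon\sqrt{\mathcal D_\chi})$.

Fix $\eta$ and $\lambda$ small, and suppose that $\mathcal E_1$ stays below a small constant $\eta_1$. By (6.2),
$$\mathcal E_\chi'+\nu_0\mathcal D_\chi\le C\sum_i\|g_i\|_{H^s}^2+C\|a\|_{L^2}^2,\qquad \|\mathcal Tg\|^2_{H^sY_{-1}}\le C\big(\mathcal D_\chi+\|a\|_{L^2}^2\big). \tag{6.3}$$

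Let $J=[t-1,t]$. Applying (F4) to the derivatives of $g$ gives
$$\int_J\|g_i\|^2_{H^{s+1/2}}\le C\int_J\big(\mathcal D_\chi+\|a\|_{L^2}^2\big).$$
Interpolate $H^s$ between $H^{s+1/2}$ and $L^2$, and use $|g_i|\le C\chi|f|_0$. We obtain
$$\mathcal E_\chi(t)+\frac{\nu_0}2\int_J\mathcal D_\chi\le\mathcal E_\chi(t-1)+C\Theta_\chi(t),\qquad \Theta_\chi(t):=\int_J\Big(\int\chi^2|f|_0^2\,dx+\|a\|_{L^2}^2\Big)dt'.$$

Inequality (6.3) also gives $\mathcal E_\chi'\le C\mathcal E_\chi+C\|a\|_{L^2}^2$. Hence $\mathcal E_\chi(t)\le C(\mathcal E_\chi(0)+\varepsilon)$ for $t\le1$, and $\mathcal E_\chi(t)\le C\int_J\mathcal D_\chi+C\Theta_\chi(t)$ for $t\ge1$. Therefore
$$(1+c)\,\mathcal E_\chi(t)\le\mathcal E_\chi(t-1)+C\Theta_\chi(t)\qquad(t\ge1), \tag{6.4}$$
with constants independent of $y$.

**Step 4: conclusion.** While $\mathcal E_1\le\eta_1$, Sobolev embedding makes $\sup_x\|f\|_{Y_0}$ small. So (4.2) holds with $T_1=0$, and (4.1) holds with $n=8$ and a fixed $K$. The $L^2_v$ bound on $Q^+(F,F)$ follows from (6.1) for a Maxwellian hotter than $M_\circ$.

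With $n=8$ we have $\gamma=1/8$. Proposition 4.1(a) and (4.3) give $\Theta_1\le C(\delta_0+\varepsilon^{1/8})$. Iterating (6.4) with $\chi=1$ yields
$$\mathcal E_1(t)\le C(\delta_0+\varepsilon^{1/8}).$$
For small $\varepsilon_0$ this is less than $\eta_1/2$. By continuity and Step 2, the solution is global and satisfies this bound for all time.

For the localized weights, Proposition 4.1(b) gives
$$\sup_y\Theta_\chi(t)\le C\int_J\big(\Lambda+\|a\|_{L^2}^2\big)\,dt'\longrightarrow0.$$
Since $\sup_y\mathcal E_\chi$ is bounded, (6.4) implies $\sup_y\mathcal E_\chi(t)\to0$. By Sobolev embedding, $\|f(t)\|_{L^\infty_xY_0}\to0$. Lemma 2.1(4) completes the proof. ∎
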